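# Trimmed Evaluation and Maximum 3-Satisfiability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a cubic polynomial with small integer coefficients can be maximised over the $n$-dimensional Boolean cube while visiting only an exponentially small fraction of its points. The algorithm cuts the cube into small boxes and estimates the maximum in each by a Moebius inversion whose top term has been trimmed away. It then searches only the boxes that the estimate cannot rule out. We prove that whenever too many boxes survive, the surviving points yield a better way to cut the cube.

As a consequence, Max-3-SAT with $n$ variables and any number of clauses can be solved deterministically in time within a polynomial factor of $(2-\delta)^n$, where $\delta=2^{-31}$. This answers a question left open by Williams's algorithm for Max-2-SAT (2004) and refutes the Max-3-SAT hypothesis of fine-grained complexity.

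## 1. Introduction

Williams's algorithm from 2004 [18] maximises a quadratic polynomial $P$ with small integer coefficients over $\{-1,1\}^n$ exponentially faster than exhaustive search. It divides the variables into three groups. No monomial meets all three, so
$$P(z_1,z_2,z_3)=P_{12}(z_1,z_2)+P_{23}(z_2,z_3)+P_{13}(z_1,z_3). \tag{1}$$
Maximising (1) amounts to finding a heaviest triangle in a graph, and fast matrix multiplication does this in subcubic time. Max-Cut and Max-2-SAT are the best known special cases.

For a cubic polynomial, (1) acquires a fourth term that depends on all three groups. The triangle becomes a clique in a 3-uniform hypergraph, to which matrix multiplication is not known to apply. Whether Max-3-SAT can nevertheless be solved in time $O((2-\epsilon)^n)$ has remained open. The negative answer is known as the *Max-3-SAT hypothesis*, and it underlies a number of conditional lower bounds [7, 12, 15].

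Björklund, Husfeldt, Kaski, and Koivisto [6] overcame a different $2^n$ barrier, that of Yates's algorithm, for colouring and domination in graphs of bounded degree. They *trim* the computation to the points that can matter. They then show that these points are few, because their family excludes certain configurations. Our algorithm for Max-3-SAT has a similar two-step structure. Since we allow any number of clauses, we have no local constraints with which to exclude configurations. We use instead the fact that no point is better than the optimum.

### 1.1. Results

Let $P$ be a polynomial of degree at most three in $n$ variables. Suppose that its coefficients are integers whose absolute values sum to at most $W$. We show how to maximise $P$ over $\{-1,1\}^n$ deterministically in time
$$O^*\bigl((2-\delta)^n\,W\bigr),\qquad \delta=2^{-31}$$
(Theorem 9). Here $O^*$ hides factors polynomial in $n$ and $\log W$.

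In *Max-3-SAT* we are given clauses with at most three literals each and seek an assignment that satisfies as many as possible. We solve this problem in time
$$O^*\bigl((2-\delta)^n\bigr)$$
(Theorem 10). The same bound holds for arbitrary Boolean constraints on three variables. For variables with $q$ values it becomes $O^*((q-\delta)^n)$. The table gives the context, with $\omega$ denoting the exponent of matrix multiplication.

| Problem | Number of clauses | Time | Source |
|---|---|---|---|
| Max-2-SAT | any | $O^*(2^{\omega n/3})$ | [18] |
| Max-SAT | at most $cn$ | $O^*((2-\epsilon_c)^n)$ | [11] |
| Max-$k$-SAT | $O(n)$ | $2^{o(n)}$ | [5, 16] |
| Max-3-SAT | any | $2^{n-n/\mathrm{polylog}\,n}$, randomised | [2] |
| Max-3-SAT | any | $O^*((2-\delta)^n)$ | this paper |

To our knowledge, the bound of Alman, Chan, and Williams [2] is the best earlier one for unrestricted instances. The recent refutations of the Exponential Time Hypothesis [4, 16] decide satisfiability at every density. Their consequences for maximisation, as surveyed in [1], concern sparse instances, whereas an instance of Max-3-SAT may have $\Theta(n^3)$ clauses. Our proof does not use these results.

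The constant $\delta$ is of no practical use, and we have not tried to optimise it. The point is that it depends neither on $n$ nor on the number of clauses.

For quadratic polynomials the same algorithm needs no matrix multiplication, and the factor $W$ disappears. This gives the bound $O^*((2-\delta)^n)$ for Max-Cut with arbitrary integer weights (Theorem 12).

### 1.2. Techniques

Fix three disjoint sets of variables, and let $T$ consist of the monomials of $P$ that meet all three. Since $P$ is cubic, $T$ is a trilinear form. Translating its arguments therefore changes it only by a function of the form (1).

Suppose we know that $|T|\le\eta$ on one large product set. We can cover most of the cube by translates of pieces of this set, which we call boxes. On each box, $P$ is within $\eta$ of a function of the form (1), which Williams's algorithm can maximise. We may then trim every box that has no point within $4\eta$ of the optimum.

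The main combinatorial contribution is a bound on what remains. If many points are within $\lambda$ of the optimum, then for some choice of three sets there is a large product set on which $|T|\le\lambda/5$. So either few boxes remain, or we can replace $\eta$ by $4\eta/5$. This statement plays a role similar to that of the intersection theorem of Chung *et al.* [9] in the argument of [6].

Several ingredients have precedents:

- Estimating a maximum block by block and then searching the surviving blocks is used by Bringmann *et al.* [8] for bounded-difference matrix products.
- Paying for a few expensive calls because each one improves a data structure is an idea of Larsen and Williams [14].
- Lemma 6 is the Cauchy–Schwarz argument familiar from Gowers's uniformity norms [13].
- Lemma 7 elaborates the standard fact that the mean of a nonnegative function bounds its Fourier coefficients.
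- Scarcity of near-optimal points is also exploited, as a hypothesis, in the quantum algorithms of Dalzell *et al.* [10].

#### Notation

For a finite set $E$ we write $Q_E=\{-1,1\}^E$. The *density* of $S\subseteq Q_E$ is $|S|/2^{|E|}$. For a point $z$ and a set $E$ of coordinates, $z^E$ is obtained from $z$ by reversing the signs on $E$, and $S^E=\{z^E: z\in S\}$. We write $[d]=\{1,\ldots,d\}$.

All polynomials are multilinear. The input is
$$P(x)=\sum_{J\subseteq V,\ |J|\le d}p_J\prod_{j\in J}x_j ,$$
where $|V|=n$, $d\in\{2,3\}$, the $p_J$ are integers, and $W=\max\{2,\sum_J|p_J|\}$. We assume that $n$ exceeds a suitable absolute constant, since smaller instances can be searched exhaustively. The parameters
$$b=\lfloor n/45\rfloor,\qquad m=5db\le n/3,\qquad \alpha=2^{-20},\qquad M=\lfloor 2^{\alpha b/6}\rfloor$$
are fixed throughout.

## 2. Trimmed Evaluation

Choose a set $D\subseteq V$ of $m$ variables. For $y\in Q_{V\setminus D}$, let $P_y$ be the polynomial on $Q_D$ obtained by substituting $y$ into $P$. We will go through all $y$, so our task is to compute $\max P_y$ in much less than $2^m$ time for almost all of them.

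For disjoint sets $E_1,\ldots,E_d\subseteq D$, the *cross part* of $P$ is the $d$-linear form
$$T(z_1,\ldots,z_d)=\sum_{j_1\in E_1,\ldots,\,j_d\in E_d}p_{\{j_1,\ldots,j_d\}}\,z_{1,j_1}\cdots z_{d,j_d},\qquad z_i\in\mathbf R^{E_i}.$$
Since $P$ has degree at most $d$, every monomial of $P$ that meets all of $E_1,\ldots,E_d$ belongs to $T$. In particular, the cross part is not affected by substituting values for the other variables.

A *frame* consists of

1. disjoint sets $E_1,\ldots,E_d\subseteq D$ with $b/4\le|E_i|\le b$, and
2. sets $G_i\subseteq Q_{E_i}$, each of density at least $2^{-b/16}$.

Its *width* is
$$\eta=\max\{\,|T(g_1,\ldots,g_d)| : g_1\in G_1,\ldots,g_d\in G_d\,\}.$$
The width is an integer between $0$ and $W$, and it does not depend on $y$.

In this section we show how to use a given frame. The first subsection recalls known material in the form that we need.

### 2.1. Williams's algorithm

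Let $A_1,\ldots,A_d$ be sets of size $M$. Call a function $F\colon A_1\times\cdots\times A_d\to\mathbf Z$ *split* if it is a sum of functions each of which omits at least one of the $d$ arguments.

Fix a point $a$ of the product. For $I\subseteq[d]$, let $z[I]$ be the point that agrees with $z$ in the positions of $I$ and with $a$ elsewhere. The Moebius transform of $I\mapsto F(z[I])$ has the top term
$$\sum_{I\subseteq[d]}(-1)^{d-|I|}F(z[I]).$$
If a function omits argument $i$, then the terms for $I$ and $I\cup\{i\}$ cancel. The top term therefore vanishes for every split $F$, which gives
$$F(z)=\sum_{I\subsetneq[d]}(-1)^{d-1-|I|}F(z[I]). \tag{2}$$
Thus a split function is determined by its values on the $d$ faces through $a$.

**Lemma 1** (Strassen [17]; Alon, Galil, and Margalit [3]). *The $(\max,+)$-product of two $M\times M$ matrices with integer entries of absolute value at most $K$ can be computed deterministically in time $KM^{\log_2 7}(\log KM)^{O(1)}$.*

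**Lemma 2** (after Williams [18]). *Let $F$ be split, with $|F|\le 2W$, and suppose that each value of $F$ can be computed in time $O^*(1)$. Then $\max F$ can be computed in time $O^*(M)$ if $d=2$, and in time $O^*(WM^{\log_2 7})$ if $d=3$.*

*Proof.* For $d=2$, equation (2) reads $F(z_1,z_2)=F(z_1,a_2)+F(a_1,z_2)-F(a_1,a_2)$, and we maximise the first two terms separately.

For $d=3$, each of the seven terms of (2) depends on at most two arguments. With $O(M^2)$ evaluations of $F$ we can collect them into matrices $F_{12},F_{23},F_{13}$ with entries of absolute value at most $14W$. Compute the $(\max,+)$-product of $F_{12}$ and $F_{23}$ by Lemma 1, add $F_{13}$, and take the largest entry. ∎

### 2.2. Boxes

Let $(E,G)$ be one of the $d$ pairs $(E_i,G_i)$ of a frame. A *bundle* is a set $A\subseteq Q_E$ of exactly $M$ points, together with a *shift* $s\in\{-2,0,2\}^E$ such that $A\subseteq G+s$. The addition takes place in $\mathbf Z^E$. Although $G$ may be an exponentially small part of $Q_E$, nearly all of $Q_E$ can be divided into bundles.

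**Algorithm B.** (*Bundles.*) Given $E$ and $G$, outputs disjoint bundles that cover all of $Q_E$ except for a set of density less than $2^{-\alpha b}$.

- **B1:** Set $X=Q_E$.
- **B2:** If $X$ has density less than $2^{-\alpha b}$, terminate.
- **B3:** Find $s\in\{-2,0,2\}^E$ that maximises $|X\cap(G+s)|$.
- **B4:** Output $M$ points of $X\cap(G+s)$ as a bundle with shift $s$, and remove them from $X$.
- **B5:** Go to B2.

**Lemma 3.** *Step B4 can always be carried out, and Algorithm B runs in time $O^*(8^b)$.*

*Proof.* The $|X||G|$ pairs $(x,g)\in X\times G$ have at most $3^{|E|}$ different differences $x-g$. Since $|E|\ge b/4$ and $\log_2(4/3)>0.41$, some $s$ satisfies
$$|X\cap(G+s)|\ \ge\ \frac{|X||G|}{3^{|E|}}\ \ge\ (4/3)^{|E|}\,2^{-\alpha b-b/16}\ \ge\ 2^{b/30}\ \ge\ M .$$
There are at most $2^b$ rounds, and each takes time $O^*(4^b)$. ∎

Run Algorithm B on all $d$ pairs of the frame. A *box* is the subset of $Q_D$ specified by one bundle $A_i$ for each $i$ and by one assignment to the variables in $D\setminus(E_1\cup\cdots\cup E_d)$. The boxes are disjoint and have $M^d$ points each. A point in no box is *stray*. There are at most $d\,2^{m-\alpha b}$ stray points, and they can be listed directly from the sets $X$ left over by Algorithm B.

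Identify a box with $A_1\times\cdots\times A_d$, and let $s_1,\ldots,s_d$ be its shifts. The *estimate* of $P_y$ on this box is
$$F(z_1,\ldots,z_d)=P_y(z_1,\ldots,z_d)-T(z_1-s_1,\ldots,z_d-s_d). \tag{3}$$

**Lemma 4.** *The estimate is split. It satisfies $|F-P_y|\le\eta$ and $|F|\le 2W$ throughout the box.*

*Proof.* By multilinearity, $T(z_1-s_1,\ldots,z_d-s_d)$ equals $T(z_1,\ldots,z_d)$ plus terms in which at least one $z_i$ is replaced by the constant $-s_i$. These further terms are split. So is $P_y-T$, because none of its monomials meets every $E_i$. Hence $F$ is split.

For the bounds, note that $z_i-s_i\in G_i$ for every $i$. The last term of (3) therefore has absolute value at most $\eta\le W$. ∎

### 2.3. Trimming

We now discard the boxes whose estimates show that they cannot contain an improvement. If too many boxes remain, we give up on the attempt.

**Algorithm S.** (*Trimmed search.*) Given $y$ and the boxes of a frame of width $\eta$, either outputs $\max P_y$ or reports "crowded".

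- **S1:** Evaluate $P_y$ at the stray points. Let $\nu$ be the largest value, or $-\infty$ if there are none.
- **S2:** For each box $\mathcal B$, compute the maximum $\mu(\mathcal B)$ of its estimate by Lemma 2. Set $\tau=\max\{\nu,\ \max_{\mathcal B}\mu(\mathcal B)-\eta\}$.
- **S3:** Call $\mathcal B$ *live* if $\mu(\mathcal B)+\eta>\tau$. If more than $2^{m-\alpha b}$ boxes are live, report "crowded" and terminate.
- **S4:** Evaluate $P_y$ at all points of all live boxes. Output the largest among these values and $\tau$.

**Lemma 5.** *Algorithm S runs in time $O^*(2^{m-\alpha b/32})$ if $d=2$, and in time $O^*(2^{m-\alpha b/32}W)$ if $d=3$. If it outputs a value, that value is $\max P_y$. If it reports "crowded", then $\eta>0$ and the set*
$$\{z\in Q_D: P_y(z)\ge\max P_y-4\eta\} \tag{4}$$
*has density at least $2^{-\alpha b}$.*

*Proof.* By Lemma 4, the maximum of $P_y$ on a box $\mathcal B$ is within $\eta$ of $\mu(\mathcal B)$. Hence
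$$\tau\le\max P_y\le\tau+2\eta .$$
At a stray point, and in a box that is not live, we have $P_y\le\tau$. So either $\max P_y=\tau$ or the maximum is attained in a live box. In both cases Step S4 is correct.

If $\eta=0$, no box is live. In general, a live box $\mathcal B$ contains a point $z$ with
$$P_y(z)\ \ge\ \mu(\mathcal B)-\eta\ >\ \tau-2\eta\ \ge\ \max P_y-4\eta .$$
The boxes are disjoint, so a report of "crowded" implies that (4) has more than $2^{m-\alpha b}$ points.

Step S1 makes at most $d\,2^{m-\alpha b}$ evaluations. Step S4 makes at most $2^{m-\alpha b}M^d\le 2^{m-\alpha b/2}$. Steps S2 and S3 treat at most $2^m/M^d$ boxes. By Lemma 2 they take time $O^*(2^m/M)$ if $d=2$, and $O^*(2^mW/M^{3-\log_2 7})$ if $d=3$. The claimed bounds follow because $(3-\log_2 7)/6>1/32$. ∎

## 3. Applications

### 3.1. The number of near-optimal points

We next show that (4) can be large only if a narrower frame exists. The first step is to find, inside any large set, a large subset that is closed under reversing a block of signs.

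**Lemma 6.** *Let $S\subseteq Q_D$ have density $\sigma$, where $\sigma^2\ge 2e^{-b/8}$, and let $U\subseteq D$ have size $b$. Then there is a set $E\subseteq U$ with $|E|\ge b/4$ such that $S\cap S^E$ has density at least $\sigma^2/2$.*

*Proof.* Choose $z\in Q_D$ and $E\subseteq U$ uniformly and independently. Conditioned on the coordinates of $z$ outside $U$, the restrictions of $z$ and $z^E$ to $U$ are independent and uniform. Let $p$ be the conditional probability that $z\in S$. Then the expected density of $S\cap S^E$ is
$$\mathbf E[p^2]\ge(\mathbf E\,p)^2=\sigma^2 .$$
By Hoeffding's inequality, $|E|<b/4$ holds with probability at most $e^{-b/8}\le\sigma^2/2$. The sets $E$ with $|E|\ge b/4$ therefore contribute at least $\sigma^2/2$ to the expectation. ∎

The second step shows that the average of a nonnegative polynomial over such reversals controls its cross parts.

Let $E_1,\ldots,E_{5d}$ be disjoint sets of variables, and divide the indices $1,\ldots,5d$ into five *teams* of $d$ indices each. For a polynomial $L$ in these variables, let $T_1,\ldots,T_5$ be its cross parts with respect to the five teams. For $z=(z_1,\ldots,z_{5d})$ with $z_i\in Q_{E_i}$, put
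$$\bar L(z)=2^{-5d}\sum_{\xi\in\{-1,1\}^{5d}}L(\xi_1z_1,\ldots,\xi_{5d}z_{5d}).$$

**Lemma 7.** *Suppose that $L$ has degree at most $d$, where $d\in\{2,3\}$, and is nonnegative on $Q_{E_1}\times\cdots\times Q_{E_{5d}}$. Then there are functions $q_i$ on $Q_{E_i}$ such that, for all $z$,*
$$\sum_{t=1}^5|T_t(z)|\ \le\ \bar L(z)\ =\ \sum_{i=1}^{5d}q_i(z_i).$$

*Proof.* For a monomial, let $O$ be the set of indices $i$ such that it has an odd number of variables in $E_i$. The substitution $z_i\mapsto\xi_iz_i$ multiplies the monomial by $\prod_{i\in O}\xi_i$. Thus $\bar L$ consists of the monomials with $O=\emptyset$. Since the degree is at most three, such a monomial is either constant or a product of two variables from the same $E_i$. This proves the equality.

For the inequality, fix $z$ and choose $c_t\in\{-1,1\}$ with $c_tT_t(z)=-|T_t(z)|$. Draw $\xi$ uniformly subject to the condition that, for every $t$, the product of the $\xi_i$ over team $t$ equals $c_t$.

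The expectation of $\prod_{i\in O}\xi_i$ is zero unless $O$ is a union of teams. For a monomial of degree at most $d$, this leaves two possibilities. Either $O=\emptyset$, or $O$ is a single team $t$ and the monomial belongs to $T_t$. Therefore
$$0\ \le\ \mathbf E\,L(\xi_1z_1,\ldots,\xi_{5d}z_{5d})\ =\ \bar L(z)+\sum_{t=1}^5c_tT_t(z)\ =\ \bar L(z)-\sum_{t=1}^5|T_t(z)| .\qquad∎$$

**Theorem 8.** *Let $y\in Q_{V\setminus D}$ and $\lambda\ge0$ be such that*
$$S=\{z\in Q_D: P_y(z)\ge\max P_y-\lambda\}$$
*has density at least $2^{-\alpha b}$. Then there is a frame of width at most $\lambda/5$, and it can be constructed from $y$ and $\lambda$ in time $O^*(4^m)$.*

*Proof.* Partition $D$ into sets $U_1,\ldots,U_{5d}$ of size $b$, and put $S_0=S$. For $i=1,\ldots,5d$, apply Lemma 6 to $S_{i-1}$ and $U_i$ to obtain $E_i\subseteq U_i$, and put
$$S_i=S_{i-1}\cap S_{i-1}^{E_i}.$$
The densities $\sigma_i$ of the sets $S_i$ satisfy $\sigma_i/2\ge(\sigma_{i-1}/2)^2$. Since $5d\le15$ and $b$ is large, we get by induction
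$$\sigma_i\ \ge\ (\sigma_0/2)^{2^{15}}\ \ge\ 2^{-b/32-2^{15}}\ \ge\ 2^{-b/20}.$$
As $2^{-b/10}\ge2e^{-b/8}$, this also shows that Lemma 6 applies at every step. Write $\sigma=2^{-b/20}$.

The set $S_i$ is closed under reversing the signs on $E_i$. Reversals commute, so it also inherits closure under the earlier reversals. Hence $S_{5d}$ is a subset of $S$ that is closed under all $5d$ of them.

By averaging, we can fix the variables in $D\setminus(E_1\cup\cdots\cup E_{5d})$ so that the corresponding section
$$S'\subseteq Q_{E_1}\times\cdots\times Q_{E_{5d}}$$
of $S_{5d}$ has density at least $\sigma$. Let $L$ be the polynomial $(\max P_y)-P_y$ with these variables fixed. It is nonnegative and has degree at most $d$. Its cross parts are the negatives of the corresponding cross parts of $P$. We have $L\le\lambda$ on $S'$, and $S'$ is closed under the reversals, so
$$\bar L(z)\le\lambda\qquad\text{for all }z\in S'. \tag{5}$$

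We now extend (5) to a product set. Let $q_1,\ldots,q_{5d}$ be the functions from Lemma 7. Let $\theta_i$ be the least value of $q_i$ for which
$$G_i=\{z_i\in Q_{E_i}: q_i(z_i)\le\theta_i\}$$
has density at least $\sigma/(5d)$. Note that $\sigma/(5d)\ge2^{-b/16}$.

By the minimality of $\theta_i$, the points $z$ with $q_i(z_i)<\theta_i$ have density less than $\sigma/(5d)$. The union of these $5d$ sets has density less than $\sigma$, so some $z\in S'$ satisfies $q_i(z_i)\ge\theta_i$ for all $i$. With (5), this gives $\sum_i\theta_i\le\lambda$. Lemma 7 now yields
$$\sum_{t=1}^5|T_t(g)|\ \le\ \sum_{i=1}^{5d}q_i(g_i)\ \le\ \lambda\qquad\text{for all }g\in G_1\times\cdots\times G_{5d}. \tag{6}$$

The pairs $(E_i,G_i)$ of each team form a frame. Let $\eta_1,\ldots,\eta_5$ be the widths of these five frames. The teams have no variables in common, so a single $g$ attains all five widths. By (6) we have $\eta_1+\cdots+\eta_5\le\lambda$, and the narrowest frame has width at most $\lambda/5$.

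For the construction, we list $S$ in time $O^*(2^m)$. We find each $E_i$ by trying all subsets of $U_i$, in time $O^*(2^{m+b})$. The section $S'$, the sets $G_i$, and the five widths are found by enumeration in time $O^*(2^m)$. ∎

In particular, let $\eta^*$ be the least width of any frame. If $\eta^*>0$, then for every $y$ fewer than $2^{m-\alpha b}$ points are within $4\eta^*$ of the maximum of $P_y$. We do not need to find such a frame in advance, since each failure of Algorithm S supplies a better one.

### 3.2. Cubic polynomials

**Algorithm X.** (*Maximisation.*) Given $P$, outputs a point of $Q_V$ at which $P$ is largest.

- **X1:** Choose disjoint sets $E_1,\ldots,E_d\subseteq D$ of size $b$, and set $G_i=Q_{E_i}$. Compute the width $\eta$ of this frame, and its bundles by Algorithm B.
- **X2:** For each $y\in Q_{V\setminus D}$, run Algorithm S with the current frame. If it reports "crowded", carry out Step X3 before moving to the next $y$.
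- **X3:** [Narrow the frame.] Compute $\max P_y$ by exhaustive search. Replace the frame by the one that Theorem 8 gives for $y$ and $\lambda=4\eta$. Recompute the width and the bundles.
- **X4:** For a $y$ with the largest value of $\max P_y$, find a maximiser $z$ of $P_y$ by exhaustive search. Output $(y,z)$.

**Theorem 9.** *Let $\delta=2^{-31}$. A polynomial of degree at most three in $n$ variables, with integer coefficients whose absolute values sum to at most $W$, can be maximised over $\{-1,1\}^n$ deterministically in time*
$$O^*\bigl((2-\delta)^n\,W\bigr).$$

*Proof.* We use Algorithm X with $d=3$. By Lemma 5, the hypothesis of Theorem 8 holds whenever Step X3 is reached. The value $\max P_y$ is computed correctly for every $y$, either by Algorithm S or in Step X3. The output is therefore optimal.

The width does not depend on $y$ and is initially at most $W$. It is a positive integer whenever Step X3 is reached, and that step reduces it to at most $4/5$ of its value. Hence Step X3 is executed at most $1+\log_{5/4}W$ times. By Theorem 8 and Lemma 3, Steps X1, X3, and X4 take total time $O^*(4^m)$, which is $O^*(2^{2n/3})$.

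By Lemma 5, the $2^{n-m}$ calls to Algorithm S take total time $O^*(2^{n-\alpha b/32}W)$. For large $n$ we have
$$\alpha b/32=2^{-25}\lfloor n/45\rfloor\ge\delta n .$$
Finally, $2^{1-\delta}\le2-\delta$ by convexity. ∎

### 3.3. Max-3-SAT

An instance of *Max-3-CSP* consists of constraints, each an arbitrary $0/1$-valued function of at most three variables. We seek an assignment that satisfies as many constraints as possible.

**Theorem 10.** *Boolean Max-3-CSP on $n$ variables, and in particular Max-3-SAT, can be solved deterministically in time within a polynomial factor (in the input length) of $(2-\delta)^n$. The same holds if the constraints carry polynomially bounded integer weights.*

*Proof.* Encode truth values as $\pm1$. A constraint $f$ on the variables $x_i,x_j,x_k$ satisfies
$$8f(x_i,x_j,x_k)=\sum_{a\in\{-1,1\}^3}f(a)\,(1+a_1x_i)(1+a_2x_j)(1+a_3x_k).$$
The right-hand side has integer coefficients whose absolute values sum to at most $64$. Constraints on fewer variables are treated in the same way by adding arguments that they ignore.

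Multiply each of these polynomials by the weight of its constraint and add them. The result is a cubic polynomial equal to eight times the satisfied weight, and its value of $W$ is polynomial in the input length. Apply Theorem 9. ∎

**Theorem 11.** *For every fixed $q\ge2$, Max-3-CSP on $n$ variables with $q$ values each can be solved deterministically in time within a polynomial factor of $(q-\delta)^n$.*

*Proof.* Divide the $q$ values into $\lfloor q/2\rfloor$ pairs and, if $q$ is odd, one singleton. Try every way of confining each variable to one of these parts. A choice that confines $j$ variables to pairs leaves a Boolean instance on $j$ variables, which we solve by Theorem 10. Up to a polynomial factor, the total time is
$$\bigl(\lfloor q/2\rfloor(2-\delta)+(q\bmod 2)\bigr)^n\le(q-\delta)^n .\qquad∎$$

### 3.4. Max-Cut with large weights

**Theorem 12.** *A polynomial of degree at most two in $n$ variables, with arbitrary integer coefficients, can be maximised over $\{-1,1\}^n$ deterministically in time within a polynomial factor (in the input length) of $(2-\delta)^n$. In particular, this holds for weighted Max-Cut and weighted Max-2-SAT.*

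*Proof.* We use Algorithm X with $d=2$. The analysis is that of Theorem 9, except that the bound of Lemma 5 now has no factor $W$. The remaining dependence on $W$ is polynomial in $\log W$.

Twice the weight of a cut is $\sum_{uv}w_{uv}(1-x_ux_v)$, and clauses are translated as in Theorem 10. ∎

## 4. Concluding Remarks

Most of the loss in $\delta$ comes from the proof of Theorem 8, which squares a density fifteen times. A more economical way to find a large set on which $\bar L$ is small would improve the constant directly.

The factor $W$ in Theorem 9 enters only through Lemma 1. Any $(\max,+)$-product algorithm with running time $M^{3-\gamma}(\log K)^{O(1)}$, for a constant $\gamma>0$, can be substituted there. This removes the factor, at the price of a different $\delta$.

Our result gives no algorithm for cliques in general 3-uniform hypergraphs. The reduction of Lincoln *et al.* [15] goes from Max-3-SAT to that problem, and Lemmas 4 and 7 rely on the objective being a polynomial. The result does, however, remove Max-3-SAT as evidence for the hardness of the hypergraph problem.

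We leave Max-$k$-SAT open for $k\ge4$. The proof meets two obstacles there. The part of $P$ that involves three given sets of variables is no longer a trilinear form independent of $y$, and the average $\bar L$ is no longer a sum of functions of single blocks. From degree six on there is a further difficulty. Maximising $-C(x)^2$ decides whether a cubic polynomial $C$ has a zero on the cube, and a target value in the middle of the range of $C$ lacks the one-sided bound that Lemma 7 exploits.
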